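\documentclass[a4paper,11pt]{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Velocity Averaging for Bloch Electrons and the\\ Classical Limit of the Maxwell--Pauli System at Finite Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
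\maketitle

\begin{abstract}
We study the classical limit of a gas of point charges with spin, moving in a periodic potential and in the electromagnetic field that they generate. We assume only that the density operators obey the Pauli principle and that mass and energy are bounded uniformly in the Planck constant. We prove that solutions of the Maxwell--Pauli system, and of the Maxwell--Schr\"odinger system, converge along subsequences and for all times to weak solutions of the Vlasov--Maxwell system for Bloch electrons. In the limit the spin precesses in the magnetic field and, if a contact interaction is present, in Silin's exchange field. There is no ultraviolet cutoff, and no smallness or regularity assumption on the data. The periodic potential is an arbitrary continuous function on the cubic torus, possibly zero. The main step extends the semiclassical averaging lemma of F.~Golse and J.~M\"oller to crystals and to fields that are only square integrable. Its non-degeneracy condition, which must also exclude resonances between light and interband transitions, is deduced from the irreducibility of the Bloch variety.
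\end{abstract}

\section{Introduction}

A collisionless gas of charged particles with dispersion relation $\eps(k)$ and velocity $v=\nabla\eps(k)$ is described by the Vlasov equation
\begin{equation}\label{Vlasov}
\partial_tf+v\cdot\nabla_xf+(E+v\times B)\cdot\nabla_kf=0,
\end{equation}
coupled to Maxwell's equations through the charge and current of $f$. In a plasma, $\eps(k)=\frac12|k|^2$. In a crystal, $k$ is the quasi-momentum, $\eps$ is a Bloch energy, and \eqref{Vlasov} is the semiclassical model of solid state physics \cite{AM}. When spin is taken into account, $f$ is a $2\times2$ matrix, and the right-hand side becomes a commutator describing precession \cite{Silin}.

For large data, the conservation laws bound $f$ in $L^1\cap L^\infty$ and $(E,B)$ in $L^2$. Unlike the Poisson equation, Maxwell's equations propagate oscillations. Along a sequence of approximate solutions, the force term is therefore a product of two weakly convergent factors. DiPerna and Lions \cite{DL} overcame this difficulty with the averaging lemmas of \cite{GLPS}: the weak formulation of \eqref{Vlasov} only involves integrals of $f$ in $k$, and these converge strongly.

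It is natural to ask whether the Vlasov--Maxwell system can be obtained, in the same generality, as the limit $\hbar\to0$ of quantum dynamics. The electrostatic case was settled for mixed states in 1993 by Lions and Paul \cite{LP} and by Markowich and Mauser \cite{MM}. For electrostatic interactions in a magnetic field, see \cite{Moller,CY}, and for the Dirac equation in an external field, see \cite{GLMMS}. With a self-consistent Maxwell field, Leopold and Saffirio \cite{LS} obtain convergence with a rate, for extended charges and regular solutions of the limit system; see also \cite{Leopold}. The limit to the Euler--Maxwell equations is studied in \cite{BenPorat}. In a crystal, the limit without fields is treated in \cite{MMP,GMMP}. Bechouche, Mauser and Poupaud \cite{BMP} handle the Poisson coupling, and Panati, Spohn and Teufel \cite{PST} handle smooth external fields, in both cases for isolated bands. None of these works reaches \eqref{Vlasov} for point charges in a self-consistent field of finite energy.

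\bigskip
Our starting point is an idea of Golse and M\"oller \cite{GM1}. If the Hilbert--Schmidt norm of a density operator is $O(\hbar^{3/2})$, its Wigner function is bounded in $L^2$. Moreover, the potential term in the Wigner equation is a derivative in momentum of a quantity controlled by the force, with no negative power of $\hbar$. Velocity averaging then applies uniformly in $\hbar$. The potential in \cite{GM1} is Lipschitz continuous. The sequel \cite{GM2} includes magnetic fields, provided that $E$, $B$ and $\hbar\nabla\times B$ are bounded in $L^\infty$.

Here we use this idea to pass to the limit in the self-consistent problem. Two obstacles must be removed. The first is that the energy controls the fields only in $L^2$, whereas the magnetic Wigner equation contains a term quadratic in $B$. The second is specific to crystals. A field of bounded energy can oscillate at frequencies of order $1/\hbar$, which are those of transitions between bands. Compactness is thus needed for all the interband components of the density operator, and not only for the band populations.

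\smallskip
The quantum system and its a priori bounds are presented in section \ref{sec:Prelim}. Section \ref{sec:Sheets} shows that no piece of a Bloch band is a nontrivial translate of another one. This is the non-degeneracy condition required for averaging, and it follows from a recent theorem of Liu \cite{Liu}. In section \ref{sec:Local} we replace the Wigner transform with a family of \emph{local states}, obtained by magnifying the density operator around each cell of the crystal in a gauge adapted to that cell. Together with the Pauli principle, this removes the first obstacle.

The averaging lemma is Theorem \ref{T-Avg} in section \ref{sec:Avg}. It states that the local states converge \emph{strongly} in time and position to stationary states of the perfect crystal.

The main result is Theorem \ref{T-Limit} in section \ref{sec:Limit}. Every sequence of solutions with $\hbar\to0$ and bounded mass and energy has a subsequence that converges, globally in time, to a weak solution of the Vlasov--Maxwell system with spin. Finally, section \ref{sec:Exist} shows that the quantum solutions in question exist for all data of finite energy.

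\section{Preliminaries}\label{sec:Prelim}

Set $\mathfrak H=L^2(\R^3;\C^2)$, with scalar product antilinear in the first argument. The trace and Hilbert--Schmidt classes are $\mathcal L^1$ and $\mathcal L^2$, and $\sigma$ is the vector of Pauli matrices. We write $Y=[-\frac12,\frac12)^3$, $\la w\ra=(1+|w|^2)^{1/2}$ and $\dot H^1=\{f\in L^6(\R^3):\nabla f\in L^2\}$. Throughout the paper we fix
\[
V\in C(\R^3/\Z^3;\R),\qquad\kappa\in[0,1],\qquad\mu\ge0 .
\]
Adding a constant to $V$, we assume $V\ge0$. The Planck constant $\hbar\in(0,1]$ is also the lattice spacing, as in \cite{BMP}.

Let $A\in\dot H^1$ be a divergence-free vector potential and $\Pi=-i\hbar\nabla-A$. Let $R=\sum_l\lambda_l|\psi_l\ra\la\psi_l|$ be a nonnegative operator on $\mathfrak H$ such that $\tr((1-\Delta)R):=\sum_l\lambda_l\|\psi_l\|^2_{H^1}<\infty$. Its density matrix, current and kinetic density are
\[
N=\sum_l\lambda_l\psi_l\psi_l^*,\qquad J=\sum_l\lambda_l\re(\psi_l^*\Pi\psi_l),\qquad\mathcal T=\sum_l\lambda_l|\Pi\psi_l|^2 .
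\]
Thus $N(x)$ is a nonnegative $2\times2$ matrix. The charge and spin densities are $\rho=\tr N$ and $S=\tr(\sigma N)$, and $|S|\le\rho$. We consider the system
\begin{gather}
i\hbar\partial_tR=[\mathcal H,R],\qquad
\mathcal H=\tfrac12\Pi^2+V(\tfrac x\hbar)+A_0-\tfrac{\kappa\hbar}2\sigma\cdot B+\mu\hbar(\rho-N),\label{vN}\\
-\Delta A_0=\rho,\qquad(\partial_t^2-\Delta)A=\mathbb PJ+\tfrac{\kappa\hbar}2\nabla\times S,\qquad\nabla\cdot A=0.\label{Wave}
\end{gather}
Here $A_0\in\dot H^1$, $E=-\nabla A_0-\partial_tA$, $B=\nabla\times A$, and $\mathbb P$ is the projection on divergence-free fields.

For $\mu=0$, this is the Maxwell--Pauli system in the Coulomb gauge if $\kappa=1$, and the Maxwell--Schr\"odinger system if $\kappa=0$. The last term of $\mathcal H$ is the Hartree--Fock operator of a repulsive contact interaction. Since $(\sigma\cdot\Pi)^2=\Pi^2-\hbar\sigma\cdot B$, the energy is a sum of nonnegative terms:
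\[
\mathcal E=\tfrac\kappa2\sum_l\lambda_l\|\sigma\cdot\Pi\psi_l\|^2
+\int_{\R^3}\Big(\tfrac{1-\kappa}2\mathcal T+V(\tfrac x\hbar)\rho+\mu\hbar\det N+\tfrac12|E|^2+\tfrac12|B|^2\Big)\dd x .
\]
Note that $\|E\|_{L^2}^2=\|\nabla A_0\|_{L^2}^2+\|\partial_tA\|_{L^2}^2$ and $\|B\|_{L^2}=\|\nabla A\|_{L^2}$.

\begin{definition}
A \emph{finite energy solution} is a pair $(R,A)$, defined for all $t\in\R$, with the following properties.

(i) The Pauli bound $0\le R(t)\le\hbar^3$ holds, and $\tr((1-\Delta)R(t))+\mathcal E(t)$ is bounded in $t$.

(ii) $R$ is continuous in $t$ for the weak operator topology, and $\rho$, $A$, $\partial_tA$ are continuous in $t$ with values in $\mathcal D'(\R^3)$.

(iii) The equations \eqref{Wave} and $\partial_t\rho+\nabla\cdot J=0$ hold in the sense of distributions, and so does
\[
i\hbar\tfrac{\mathrm d}{\mathrm dt}\la u,Ru'\ra=\la\mathcal Hu,Ru'\ra-\la Ru,\mathcal Hu'\ra\qquad\text{for all }u,u'\in H^2(\R^3;\C^2).
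\]
\end{definition}

By (i) and the Sobolev embeddings, $\mathcal H(t)$ is bounded from $H^2$ to $L^2$ uniformly in $t$, so that (iii) makes sense. The Pauli bound gives $\tr R^2\le\hbar^3\tr R$, which is the mixed state condition of \cite{GM1}.

\begin{lemma}\label{L-Apriori}
Assume that $0\le R\le\hbar^3$ and $\tr R+\mathcal E\le M$, and set $\mathcal K=\rho+\rho^{5/3}+\mathcal T$. Then
\begin{equation}\label{Apriori}
\|\mathcal K\|_{L^1}+\|J\|_{L^1}+\|J\|_{L^{5/4}}+\hbar^{3/4}\|\rho\|_{L^2}\le C_M ,
\end{equation}
with $C_M$ independent of $\hbar$. Moreover, for each $z\in\R^3$,
\begin{equation}\label{CellL2}
\|\rho(z+\hbar\,\cdot)\|_{L^2(Y)}\le C\Big(\int_Y\mathcal K(z+\hbar w)\dd w\Big)^{3/4}.
\end{equation}
\end{lemma}

\begin{proof}
Set $K=\int\mathcal T\dd x<\infty$. For $0\le R\le\hbar^3$, the magnetic Lieb--Thirring inequality \cite[Chapter 4]{LiebSeiringer} states that $\int\rho^{5/3}\dd x\le CK$, with $C$ independent of $A$ and $\hbar$. The Cauchy--Schwarz inequality gives $|J|\le\sqrt{\rho\mathcal T}$ and $\hbar|\nabla\sqrt\rho|\le\sqrt{\mathcal T}$. By the H\"older and Sobolev inequalities,
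\[
\|\rho\|_{L^2}\le\|\rho\|_{L^{5/3}}^{5/8}\|\rho\|_{L^3}^{3/8}\le CK^{3/8}(\hbar^{-2}K)^{3/8}.
\]
The same two inequalities on $Y$, applied to $\rho(z+\hbar\,\cdot)$, give \eqref{CellL2}. Finally,
\[
K\le2\mathcal E+\hbar\|B\|_{L^2}\|\rho\|_{L^2}\le2M+CM^{1/2}\hbar^{1/4}K^{3/4}.
\]
Hence $K\le C_M$, and \eqref{Apriori} follows.
\end{proof}

Next we recall the Bloch decomposition; see \cite{Kuchment}. The microscopic position variable is $w$, and
\[
p=-i\nabla_w,\qquad H=\tfrac12p^2+V(w),\qquad\tau_nu=u(\cdot-n)\quad(n\in\Z^3).
\]
We set $\T^3=\R^3/2\pi\Z^3$, and \emph{$\mathrm dk$ always denotes Lebesgue measure divided by $(2\pi)^3$}. The Bloch transform $u^\sharp(k,w)=\sum_nu(w+n)e^{-ik\cdot(w+n)}$ satisfies
\[
u(w)=\int_{\T^3}e^{ik\cdot w}u^\sharp(k,w)\dd k,\qquad\la u,u'\ra=\int_{\T^3}\la u^\sharp(k),u'^\sharp(k)\ra_{L^2(Y)}\dd k .
\]
It turns $\tau_n$, $w$, $p$ and $H$ into $e^{-in\cdot k}$, $i\nabla_k$, $p+k$ and $H(k)=\frac12(p+k)^2+V$, the last operator acting on periodic functions. For real $k$, let $\eps_1(k)\le\eps_2(k)\le\dots$ be the eigenvalues of $H(k)$ on scalar functions, with orthonormal eigenfunctions $\varphi_j(k,\cdot)$. A bounded operator $\gamma$ that commutes with all the $\tau_n$ is a direct integral of fibers $\gamma(k)$. We identify a function $c=\sum_mc_me^{-im\cdot k}\in C^\infty(\T^3)$ with the operator $\sum_mc_m\tau_m$.

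\section{Bloch sheets and the non-degeneracy condition}\label{sec:Sheets}

The functions $\eps_j$ need not be smooth where they meet. We work instead with analytic branches.

\begin{definition}
A \emph{sheet} $(\mathcal O,\eps,\varphi)$ consists of an open ball $\mathcal O\subset\R^3$ of radius at most $1$, a real analytic function $\eps:\mathcal O\to\R$, and a smooth map $\varphi:\mathcal O\to H^2(\R^3/\Z^3)$, such that
\[
H(k)\varphi(k)=\eps(k)\varphi(k),\qquad\|\varphi(k)\|_{L^2(Y)}=1.
\]
The \emph{wave packets} on this sheet are the functions
\[
u_\Phi(w)=\int_{\mathcal O}\Phi(k)e^{ik\cdot w}\varphi(k,w)\dd k,\qquad\Phi\in C_c^\infty(\mathcal O;\R).
\]
\end{definition}

We also regard $\mathcal O$ as a subset of $\T^3$. The intersection in $\T^3$ of two such balls is connected. Differentiating the eigenvalue equation gives the velocity
\begin{equation}\label{FH}
v(k):=\nabla\eps(k)=\la\varphi(k),(p+k)\varphi(k)\ra_{L^2(Y)} .
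\end{equation}
Since $u_\Phi^\sharp=\Phi\varphi$ is smooth in $k$, wave packets belong to the space $X$ of scalar functions with finite norm
\[
\|u\|_X=\|\la w\ra^7u\|_{H^2(\R^3)} .
\]

The Bloch variety $\mathcal B$ is the set of $(k,\lambda)\in\C^3\times\C$ such that $\lambda$ is an eigenvalue of $H(k)$. It is the zero set of a nontrivial entire function, and it is invariant under the translations of $k$ by $2\pi\Z^3$ \cite{Kuchment}. We use the following result, which is obvious when $V=0$.

\begin{theorem}[{Liu \cite[Theorem 1.1]{Liu}}]\label{T-Liu}
For each $V\in C(\R^3/\Z^3)$, any two irreducible components of $\mathcal B$ differ by a translation of $k$ by an element of $2\pi\Z^3$.
\end{theorem}

\begin{proposition}\label{P-Nest}
(1) For a.e.\ $k\in\R^3$, all the eigenvalues of $H(k)$ are simple. The wave packets span a dense subspace of $L^2(\R^3)$.

(2) Let $\eps,\eps'$ be the energies of two sheets and let $(\omega,q)\in\R\times\R^3$. If $\omega+\eps(k+q)-\eps'(k)$ vanishes on a nonempty open set, then $\omega=0$ and $q\in2\pi\Z^3$.

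(3) On each sheet, and for each $(s,\xi)\in\R^4\setminus\{0\}$, one has $s+\xi\cdot v(k)\ne0$ for a.e.\ $k$.
\end{proposition}

\begin{proof}
(1) Near a point of $\mathcal B$, restrict $H(k)$ to the range of the corresponding Riesz projection, and let $d(k,\lambda)$ be the characteristic polynomial of this restriction. The set $\mathcal B_2\subset\mathcal B$ of eigenvalues with algebraic multiplicity at least $2$ is locally $\{d=\partial_\lambda d=0\}$. Hence it is analytic, and it is periodic in $k$.

If $\mathcal B_2$ had dimension $3$, it would contain a component of $\mathcal B$, hence all of $\mathcal B$ by Theorem \ref{T-Liu}. This is impossible because the ground state of $H(0)$ is simple. So the discriminant of $d(k,\cdot)$ does not vanish identically, and its real zeros form a null set. A countable covering gives the first assertion.

Each simple eigenvalue lies on a sheet, by analytic perturbation theory. If $u$ is orthogonal to all wave packets, it follows that $\la\varphi_j(k),u^\sharp(k)\ra=0$ for all $j$ and a.e.\ $k$, so that $u=0$.

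(2) The hypersurfaces $\mathcal B$ and $\{(k,\lambda):(k+q,\lambda-\omega)\in\mathcal B\}$ both contain a piece of the graph of the holomorphic extension of $\eps'$. They have therefore a common irreducible component. By Theorem \ref{T-Liu}, each of them is the union of the lattice translates of that component, so that they coincide. In particular $\eps_1(k+q)=\eps_1(k)-\omega$ for all real $k$. Minimizing in $k$ gives $\omega=0$, and then $\eps_1(q)=\eps_1(0)$.

Let $\varphi_0>0$ be the ground state of $H(0)$, and set $f=e^{iq\cdot w}\varphi_1(q,w)/\varphi_0$. Then $\nabla\cdot(\varphi_0^2\nabla f)=0$. Since $\bar f\varphi_0^2\nabla f$ is periodic, integrating its divergence gives $\int_Y\varphi_0^2|\nabla f|^2\dd w=0$. Thus $f$ is a nonzero constant, and $f(w+n)=e^{iq\cdot n}f(w)$ forces $q\in2\pi\Z^3$.

(3) Otherwise $s+\xi\cdot\nabla\eps\equiv0$ by analyticity. Then $rs+\eps(k+r\xi)-\eps(k)=0$ on an open set for all small $r>0$, which contradicts (2).
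\end{proof}

Proposition \ref{P-Nest} enters the averaging lemma in the following form. Take two sheets $(\mathcal O,\eps,\varphi)$ and $(\mathcal O',\eps',\varphi')$, and real cutoffs $\zeta\in C_c^\infty(\mathcal O)$, $\zeta'\in C_c^\infty(\mathcal O')$. On $\mathcal O_q=(\mathcal O-q)\cap\mathcal O'\subset\T^3$, set
\[
\theta_{\omega,q}(k)=\omega+\eps(k+q)-\eps'(k),\qquad\zeta_q(k)=\zeta(k+q)\zeta'(k).
\]

\begin{lemma}\label{L-Mult}
For each $\delta>0$ there exists $C_\delta$ with the following property. For each nonzero $(\omega,q)\in\R\times[-\pi,\pi]^3$, there is $\beta\in C^\infty(\T^3)$, supported in $\supp\zeta_q$, such that
\[
\|\zeta_q-\theta_{\omega,q}\beta\|_{L^2(\T^3)}\le\delta,\qquad\|\beta\|_{H^9(\T^3)}\le\frac{C_\delta}{|(\omega,q)|}.
\]
\end{lemma}

\begin{proof}
Otherwise there are $\delta>0$ and a sequence $(\omega_j,q_j)$ for which the conclusion fails with the constant $j$. In particular $\zeta_{q_j}\ne0$. We may assume that $q_j\to q$. For large $j$, the supports of the $\zeta_{q_j}$ then lie in a fixed compact subset of $\mathcal O_q$, which is thus nonempty.

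We claim that, along a subsequence, there are numbers $r_j\ge c|(\omega_j,q_j)|$, with $c>0$, such that $\theta_j:=\theta_{\omega_j,q_j}/r_j$ converges in $C^\infty_{loc}(\mathcal O_q)$ to a function $\theta$ that is nonzero a.e. There are three cases.

If $|\omega_j|\to\infty$, take $r_j=|\omega_j|$, so that $\theta=\pm1$.

If $\omega_j\to\omega$ and $\theta_{\omega,q}\not\equiv0$, take $r_j=1$. Then $\theta=\theta_{\omega,q}$ is a nontrivial analytic function on a connected set.

If $\omega_j\to\omega$ and $\theta_{\omega,q}\equiv0$, then $(\omega,q)=0$ by Proposition \ref{P-Nest} (2), and $\eps=\eps'$ on $\mathcal O_0$. Take $r_j=|(\omega_j,q_j)|$. We may assume that $(\omega_j,q_j)/r_j$ tends to a unit vector $(s,\xi)$. Then $\theta=s+\xi\cdot v$, and Proposition \ref{P-Nest} (3) applies.

Now set $\beta_j=r_j^{-1}\zeta_{q_j}\theta_j/(\theta_j^2+\alpha^2)$ with $\alpha>0$. Then
\[
\zeta_{q_j}-\theta_{\omega_j,q_j}\beta_j\to\frac{\alpha^2\zeta_q}{\theta^2+\alpha^2}\quad\text{uniformly}.
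\]
By dominated convergence, we can fix $\alpha$ so that this limit has $L^2$ norm less than $\delta$. For this $\alpha$, the sequence $r_j\beta_j$ is bounded in $H^9$. This is a contradiction for large $j$.
\end{proof}

\section{Local states and the von Neumann equation}\label{sec:Local}

In sections \ref{sec:Local}--\ref{sec:Limit}, $(R_\hbar,A_\hbar)$ is a sequence of finite energy solutions, indexed by $\hbar\to0$, such that
\begin{equation}\label{Hyp}
\sup_\hbar\,\sup_{t\in\R}\big(\tr R_\hbar(t)+\mathcal E_\hbar(t)\big)<\infty .
\end{equation}
Constants $C$ are independent of $\hbar$ and $t$. In this section we omit the index $\hbar$.

For $z\in\hbar\Z^3$, let $\bar A(t,z)$ and $\bar A_0(t,z)$ be the means of $A(t)$ and $A_0(t)$ on the cell $z+\hbar Y$. Define a unitary operator $U_z(t)$ on $\mathfrak H$, and the \emph{local state} $\gamma(t,z)$, by
\begin{equation}\label{DefGamma}
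(U_zu)(z+\hbar w)=\hbar^{-3/2}e^{i\bar A(t,z)\cdot w}u(w),\qquad\gamma(t,z)=\hbar^{-3}U_z^*R(t)U_z .
\end{equation}
Then $0\le\gamma\le1$, and the density matrix of $\gamma(t,z)$ is $w\mapsto N(t,z+\hbar w)$. This is an operator version of periodic unfolding \cite{CDG}. The phase is a linear approximation of the gauge factor of Stratonovich \cite{Strat} used in \cite{GM2}.

A function of $z\in\hbar\Z^3$ is identified with the function of $x\in\R^3$ that is constant on each cell $z+\hbar Y$. With this convention,
\begin{equation}\label{Unfold}
\iint\vartheta(w)f(z+\hbar w)\dd w\dd x=\int\Theta(\tfrac x\hbar)f(x)\dd x,\qquad\Theta=\sum_{n\in\Z^3}\tau_n\vartheta .
\end{equation}

From now on $u,u'$ denote scalar functions. If $G$ is an operator on $\mathfrak H$ and $(\mathbf s_1,\mathbf s_2)$ is the canonical basis of $\C^2$, then $Gu$ is the matrix-valued function with columns $G(u\mathbf s_l)$, and $\la u|G|u'\ra$ is the $2\times2$ matrix with entries $\la u\mathbf s_j,G(u'\mathbf s_l)\ra$. Commutators with unbounded symmetric operators are understood as forms. We introduce
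\[
a(t,z,w)=\frac{A(t,z+\hbar w)-\bar A(t,z)}\hbar,\qquad
a_0(t,z,w)=\frac{A_0(t,z+\hbar w)-\bar A_0(t,z)}\hbar,
\]
and, for $n\in\Z^3$,
\[
b_n(t,z)=\frac{\bar A(t,z+\hbar n)-\bar A(t,z)}\hbar=\int_{n+Y}a(t,z,w)\dd w .
\]

\begin{lemma}\label{L-Ident}
For all $u,u'\in X$,
\begin{equation}\label{EqT}
i\hbar\partial_t\la u|\gamma|u'\ra=\la u|[H+\hbar Q,\gamma]|u'\ra,
\end{equation}
where
\[
Q=-a\cdot p+\tfrac\hbar2|a|^2+a_0+\partial_t\bar A\cdot w-\tfrac\kappa2\sigma\cdot(\nabla_w\times a)+\mu(\rho-N)(t,z+\hbar w).
\]
For all $n\in\Z^3$,
\begin{equation}\label{EqS}
\gamma(t,z+\hbar n)=e^{-i\hbar b_n\cdot w}\,\tau_n^*\gamma(t,z)\tau_n\,e^{i\hbar b_n\cdot w}.
\end{equation}
\end{lemma}

\begin{proof}
One has $U_z^*\Pi U_z=p-\hbar a$ and $\nabla_w\cdot a=0$. Hence
\[
U_z^*\mathcal HU_z=H+\bar A_0+\hbar(Q-\partial_t\bar A\cdot w).
\]
For fixed $\hbar$, the form $R(t)$ is Lipschitz in $t$ on $H^2\times H^2$. The map $t\mapsto U_zu\in H^2$ is Lipschitz too, with derivative $U_z(i\partial_t\bar A\cdot w)u$. The product rule gives \eqref{EqT}, since the scalar $\bar A_0$ drops out of the commutator. Identity \eqref{EqS} follows from $U_{z+\hbar n}=e^{-i\bar A(t,z)\cdot n}U_z\tau_ne^{i\hbar b_n\cdot w}$.
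\end{proof}

We define $D_n(t,z)$ by
\begin{equation}\label{DefD}
\gamma(t,z+\hbar n)=\tau_n^*\gamma(t,z)\tau_n+\hbar D_n(t,z).
\end{equation}

\begin{lemma}\label{L-Bounds}
There are functions $g_1,g_2\ge0$ of $(t,z)$, with $\|g_1(t)\|_{L^2}+\|g_2(t)\|_{L^{4/3}}\le C$, such that for all $u,u'\in X$ and $n\in\Z^3$,
\begin{gather}
\|\la w\ra^{-2}\nabla_w(a,a_0)\|_{L^2_w}+\|\la w\ra^{-3}(a,a_0)\|_{L^6_w}+|\partial_t\bar A|+\la n\ra^{-3}|b_n|\le Cg_1,\label{Bda}\\
\|\la w\ra Qu\|_{L^2_w}\le C(g_1+g_2)\|u\|_X,\qquad|\la u|D_n|u'\ra|\le C\la n\ra^3g_1\|u\|_X\|u'\|_X,\label{BdQ}\\
\int\|\gamma u\|^2_{L^2_w}\dd x\le C\|u\|_X^2 .\label{BdMass}
\end{gather}
Moreover, for each real $\chi\in C_c^\infty(\R^3_w)$,
\begin{equation}\label{BdKin}
\int\|\chi\hbar a\gamma^{1/2}\|_{\mathcal L^2}^2\dd x\le C_\chi\hbar^{1/5},\qquad\int\|p\chi\gamma^{1/2}\|^2_{\mathcal L^2}\dd x\le C_\chi .
\end{equation}
\end{lemma}

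\begin{proof}
Set
\[
g_1^2=\int\la w\ra^{-4}\big(|\nabla_{t,x}A|^2+|\nabla A_0|^2\big)(t,z+\hbar w)\dd w,
\]
\[
g_2=\hbar g_1^2+\sum_n\la n\ra^{-4}\|\rho(t,z+\hbar n+\hbar\,\cdot)\|_{L^2(Y)} .
\]
By \eqref{Unfold} and \eqref{Hyp}, $\|g_1(t)\|_{L^2}\le C$. Since $g_1$ is constant on cells of volume $\hbar^3$, this implies $g_1\le C\hbar^{-3/2}$, and therefore
\begin{equation}\label{g1}
\|\hbar g_1^2\|_{L^{4/3}}\le C\hbar^{1/4},\qquad\|\hbar g_1\|_{L^5}\le C\hbar^{1/10}.
\end{equation}
The bound on $g_2$ follows from \eqref{g1}, \eqref{CellL2}, \eqref{Apriori} and Minkowski's inequality.

The bounds on $\nabla_w(a,a_0)$ and $\partial_t\bar A$ are immediate. On the ball $B(0,L)\supset Y$, $L\ge1$, one has $\|\nabla_wa\|_{L^2}\le CL^2g_1$. By the Sobolev--Poincar\'e inequality, $a$ differs from its mean on this ball by at most $CL^2g_1$ in $L^6$. Since $\int_Ya\dd w=0$, the mean is itself bounded by $CL^2g_1$. Hence $\|a\|_{L^6(B(0,L))}\le CL^{5/2}g_1$, and likewise for $a_0$. Summing over dyadic shells gives the $L^6$ bound in \eqref{Bda}, which implies the bound on $b_n$.

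The bound on $Qu$ follows term by term from \eqref{Bda} and H\"older's inequality, because $\|u\|_X$ controls $\la w\ra^7u$ in $L^2\cap L^\infty$ and $\la w\ra^7\nabla u$ in $L^3$. The bound on $D_n$ follows from \eqref{EqS}, from $\|\gamma\|\le1$ and from $|e^{i\hbar b_n\cdot w}-1|\le\hbar|b_n||w|$.

Since $\gamma^2\le\gamma$,
\[
\|\gamma u\|_{L^2_w}^2\le C\|\la w\ra^2u\|_{L^2}^2\int\la w\ra^{-4}\rho(t,z+\hbar w)\dd w,
\]
and \eqref{BdMass} follows from \eqref{Unfold}. Next,
\[
\|\chi\hbar a\gamma^{1/2}\|_{\mathcal L^2}^2=\int\chi^2|\hbar a|^2\rho(t,z+\hbar w)\dd w\le C_\chi(\hbar g_1)^2\|\rho(t,z+\hbar\,\cdot)\|_{L^{5/3}(\supp\chi)}.
\]
The integral in $x$ of the right-hand side is at most $C_\chi\|\hbar g_1\|_{L^5}^2\|\rho\|_{L^{5/3}}\le C_\chi\hbar^{1/5}$. Finally, $p\chi=\chi(p-\hbar a)+\chi\hbar a-i\nabla\chi$ and
\begin{equation}\label{LocKin}
\|\chi(p-\hbar a)\gamma^{1/2}\|^2_{\mathcal L^2}=\int\chi(w)^2\,\mathcal T(t,z+\hbar w)\dd w .
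\end{equation}
With \eqref{Apriori}, this gives the second bound in \eqref{BdKin}.
\end{proof}

\section{Semiclassical velocity averaging for Bloch electrons}\label{sec:Avg}

The matrix elements $\la u|\gamma_\hbar(t,x)|u'\ra$ take the place of the velocity averages of the Wigner function. The next theorem asserts that all of them are strongly compact.

\begin{theorem}\label{T-Avg}
Assume \eqref{Hyp}. There are a subsequence and measurable $2\times2$ matrices $F_j(t,x,k)$ on $\R\times\R^3\times\T^3$, with $0\le F_j\le I$, such that the periodic operators $\gamma(t,x)$ with fibers
\begin{equation}\label{LocEq}
\gamma(t,x,k)=\sum_{j\ge1}|\varphi_j(k)\ra\la\varphi_j(k)|\otimes F_j(t,x,k)
\end{equation}
have the following properties, for all $u,u'\in L^2(\R^3)$, all real $\chi\in C_c^\infty(\R^3)$ and all $r\in[1,\infty)$.

(1) $\la u|\gamma_\hbar|u'\ra\to\la u|\gamma|u'\ra$ in $L^r_{loc}(\R^4)$.

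(2) $\chi\gamma_\hbar u\to\chi\gamma u$ in $L^r_{loc}(\R^4;L^2_w)$.

(3) $\chi\gamma_\hbar\chi\to\chi\gamma\chi$ in $L^1_{loc}(\R^4;\mathcal L^1)$, and $\tr(p\chi\gamma_\hbar\chi)\to\tr(p\chi\gamma\chi)$ in $L^1_{loc}(\R^4)$.
\end{theorem}

\begin{proof}
Since $0\le\gamma_\hbar\le1$, we can extract a subsequence such that all matrix elements of $\gamma_\hbar$ converge weakly-$*$ in $L^\infty(\R^4)$ to those of a weakly measurable family $0\le\gamma(t,x)\le1$.

\smallskip
\emph{Step 1: the form of the limit.} Letting $\hbar\to0$ in \eqref{EqT} and \eqref{DefD}, and using \eqref{BdQ}, we find that
\[
\la u|[H,\gamma]|u'\ra=0,\qquad\la u|\tau_n^*\gamma\tau_n|u'\ra=\la u|\gamma|u'\ra\qquad\text{a.e.}
\]
for all $u,u'\in X$. Take $u,u'$ in a countable set that is dense in $H^2$. It follows that, for a.e.\ $(t,x)$, the operator $\gamma(t,x)$ commutes with the $\tau_n$ and with the resolvent of $H$. Its fibers commute with $H(k)$, and Proposition \ref{P-Nest} (1) gives \eqref{LocEq}.

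\smallskip
\emph{Step 2: a kinetic equation.} By Proposition \ref{P-Nest} (1) and the bound $\|\gamma_\hbar\|\le1$, it suffices to prove (1) for $r=2$ and for wave packets $u=u_\Phi$, $u'=u_{\Phi'}$ on two sheets $(\mathcal O,\eps,\varphi)$, $(\mathcal O',\eps',\varphi')$. Choose the cutoffs $\zeta,\zeta'$ of Lemma \ref{L-Mult} equal to $1$ on $\supp\Phi$, $\supp\Phi'$. Choose real functions $\tilde\eps,\tilde\eps'\in C^\infty(\T^3)$ equal to $\eps,\eps'$ near $\supp\zeta$, $\supp\zeta'$. Then
\[
\zeta u=u,\qquad\zeta'u'=u',\qquad Hu=\tilde\eps u,\qquad Hu'=\tilde\eps'u'.
\]
Consider the following local variant of the Wigner--Bloch series of \cite{MMP,BMP}:
\[
W=W[u,u'](t,z,k)=\sum_{n\in\Z^3}\la u|\gamma_\hbar(t,z)|\tau_nu'\ra e^{in\cdot k}.
\]
Its velocity average is $\int W\dd k=\la u|\gamma_\hbar|u'\ra$. By Parseval's identity, $\|W\|_{L^2_k}\le\|\Phi'\|_{L^\infty}\|\gamma_\hbar u\|_{L^2_w}$. Hence $W$ is bounded in $L^\infty_tL^2_{x,k}$, by \eqref{BdMass}.

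Let $c=\sum_mc_me^{-im\cdot k}$ be smooth and real. Clearly $W[u,cu']=c(k)W$. By \eqref{DefD},
\begin{equation}\label{Shift}
\tau_m\gamma_\hbar(t,z)=\big(\gamma_\hbar(t,z-\hbar m)-\hbar D_{-m}(t,z)\big)\tau_m ,
\end{equation}
so that
\begin{equation}\label{Left}
W[cu,u'](t,z,k)=\sum_mc_me^{-im\cdot k}W(t,z-\hbar m,k)-\hbar T_c(t,z,k).
\end{equation}
Here and below,
\[
T_c=\sum_ne^{in\cdot k}\sum_mc_m\la u|D_{-m}|\tau_{m+n}u'\ra,\qquad
T_Q=\sum_ne^{in\cdot k}\la u|[Q,\gamma_\hbar]|\tau_nu'\ra .
\]
One has $\|\tau_nu'\|_X\le C\la n\ra^7$, and $c_m$ decreases rapidly. By \eqref{BdQ}, the $n$th Fourier coefficients of $T_c$ and $T_Q$ are $O(\la n\ra^7g_1)$ and $O(\la n\ra^7(g_1+g_2))$ respectively. Thus
\begin{equation}\label{BdT}
\|T_c\|_{H^{-9}_k}\le Cg_1,\qquad\|T_Q\|_{H^{-9}_k}\le C(g_1+g_2).
\end{equation}
As in \cite{GM1}, the fields cost derivatives in the momentum variable, but no negative power of $\hbar$.

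Let $\mathcal F$ be the Fourier transform on $\R\times\hbar\Z^3$:
\[
\mathcal Ff(s,\xi)=\hbar^3\sum_z\int f(t,z)e^{-i(st+\xi\cdot z)}\dd t,\qquad s\in\R,\quad\hbar\xi\in[-\pi,\pi]^3 .
\]
Fix $\eta\in C_c^\infty(\R_t)$ and set $\widehat W=\mathcal F(\eta W)$. After multiplication by $\eta$, the sum in \eqref{Left} has Fourier transform $c(k+\hbar\xi)\widehat W$. We apply this with $c=\tilde\eps$ in \eqref{EqT}, and with $c=\zeta$ in the identity $W=\zeta'W[\zeta u,u']$. We obtain
\begin{gather}
\big(\hbar s+\tilde\eps(k+\hbar\xi)-\tilde\eps'(k)\big)\widehat W=-\hbar\mathcal FT,\qquad T=\eta(T_Q-T_{\tilde\eps})+i(\partial_t\eta)W,\label{Kin}\\
\widehat W=\zeta_{\hbar\xi}\widehat W-\hbar\zeta'\mathcal F(\eta T_\zeta).\label{Loc}
\end{gather}
By \eqref{BdT}, $T=T_1+T_2$, where $T_1$ is bounded in $L^2_tL^2_xH^{-9}_k$ and $T_2$ is bounded in $L^2_tL^{4/3}_xH^{-9}_k$.

\smallskip
\emph{Step 3: averaging.} Set $Z=\eta\la u|\gamma_\hbar|u'\ra$, so that $\mathcal FZ=\int\widehat W\dd k$. For $(s,\xi)\ne0$, apply Lemma \ref{L-Mult} with $(\omega,q)=(\hbar s,\hbar\xi)$. Insert $\zeta_q=(\zeta_q-\theta_{\omega,q}\beta)+\theta_{\omega,q}\beta$ in \eqref{Loc}, integrate in $k$, and use \eqref{Kin}. This gives
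\begin{equation}\label{Pointwise}
|\mathcal FZ|\le\delta\|\widehat W\|_{L^2_k}+\frac{C_\delta}{|(s,\xi)|}\|\mathcal FT\|_{H^{-9}_k}+C\hbar\|\mathcal F(\eta T_\zeta)\|_{H^{-9}_k}.
\end{equation}
Let $L\ge1$. If $|(s,\xi)|>L$, then $|(s,\xi)|^{-2}\le2(L^2+|\xi|^2)^{-1}$. We use Plancherel's theorem in $t$, the Cauchy--Schwarz inequality in $\xi$, and the Hausdorff--Young inequality in $x$ for functions with values in a Hilbert space. All constants are independent of $\hbar$, and
\[
\iint_{|(s,\xi)|>L}\frac{\|\mathcal FT_2\|^2_{H^{-9}_k}}{|(s,\xi)|^2}\dd s\dd\xi
\le C\Big\|\frac1{L^2+|\xi|^2}\Big\|_{L^2(\R^3)}\|T_2\|^2_{L^2_tL^{4/3}_xH^{-9}_k}\le\frac C{\sqrt L}.
\]
The other terms in \eqref{Pointwise} are estimated by Plancherel's theorem. Hence
\begin{equation}\label{Tail}
\iint_{|(s,\xi)|>L}|\mathcal FZ|^2\dd s\dd\xi\le C\big(\delta^2+C_\delta^2L^{-1/2}+\hbar^2\big).
\end{equation}
For fixed $L$ and $\hbar<\pi/L$, the part of $Z$ with frequencies $|(s,\xi)|\le L$ is the restriction to $\R\times\hbar\Z^3$ of a function that is bounded and Lipschitz on $\R^4$, uniformly in $\hbar$. By Ascoli's theorem, these parts form a relatively compact sequence in $L^2_{loc}(\R^4)$. Choosing $\delta$ small and then $L$ large in \eqref{Tail} shows that the sequence $Z$ is relatively compact as well. Its weak limit is already known, and (1) follows.

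\smallskip
\emph{Step 4: high energies.} Let $\Omega$ be an open ball containing $\supp\chi$. Let $(f_l)$ be an orthonormal basis of $L^2(\Omega;\C^2)$ made of Dirichlet eigenfunctions of $-\Delta$, with eigenvalues $\nu_l$. Let $P_\nu$ be the finite rank projection on the $f_l$ with $\nu_l\le\nu$. The quantity
\[
K_\hbar:=\|p\chi\gamma_\hbar^{1/2}\|_{\mathcal L^2}^2=\sum_l\nu_l\la\chi f_l,\gamma_\hbar\chi f_l\ra
\]
is bounded in $L^\infty_tL^1_x$ by \eqref{BdKin}. By Fatou's lemma, so is the same quantity for $\gamma$. Since $\|(1-P_\nu)\chi\gamma_\hbar^{1/2}\|^2_{\mathcal L^2}\le K_\hbar/\nu$, one has
\begin{gather*}
\|(1-P_\nu)\chi\gamma_\hbar u\|_{L^2_w}^2\le C\nu^{-1}K_\hbar\|u\|_{L^2}^2,\\
\|\chi\gamma_\hbar\chi-P_\nu\chi\gamma_\hbar\chi P_\nu\|_{\mathcal L^1}+|\tr(p\chi\gamma_\hbar\chi(1-P_\nu))|\le C\nu^{-1/2}K_\hbar,
\end{gather*}
and likewise for $\gamma$. On the other hand, $P_\nu\chi\gamma_\hbar u$, $P_\nu\chi\gamma_\hbar\chi P_\nu$ and $\tr(p\chi\gamma_\hbar\chi P_\nu)$ involve finitely many matrix elements of $\gamma_\hbar$, and converge by (1). Letting $\nu\to\infty$ gives (3), and (2) for $r=2$. The other exponents follow from $\|\gamma_\hbar\|\le1$.
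\end{proof}

\begin{remark}
The wave equation in \eqref{Wave} has not been used. Theorem \ref{T-Avg} therefore holds for any potentials in the Coulomb gauge with $E$ and $B$ bounded in $L^\infty_tL^2_x$, provided that mass and kinetic energy are bounded. Compared with \cite[Theorem 1]{GM2}, the $L^\infty$ bounds on $E$, $B$ and $\hbar\nabla\times B$ are no longer needed, and a crystal is allowed. In exchange, we assume the Pauli bound, which is stronger than a Hilbert--Schmidt bound. It is the Pauli bound that controls the product of a rough field and a local state in \eqref{BdT}.
\end{remark}

\begin{remark}
Condition (3) of Proposition \ref{P-Nest} is the usual hypothesis of compactness by averaging \cite{GLPS}. It deals with the frequencies $|(s,\xi)|\ll1/\hbar$. At frequencies of order $1/\hbar$, the symbol in \eqref{Kin} vanishes when an electron can change sheet by exchanging a quantum of frequency $(s,\xi)$ with the field. Condition (2) says that, for each such quantum, this happens only for a null set of quasi-momenta.
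\end{remark}

\section{Using Theorem \ref{T-Avg} to derive the Vlasov--Maxwell system}\label{sec:Limit}

We first define the initial data of the limit problem. Along a subsequence, $(E_\hbar,B_\hbar)(0)$ converges weakly in $L^2$ to some $(E^{in},B^{in})$, and the matrix elements of $\gamma_\hbar(0,\cdot)$ converge weakly-$*$ in $L^\infty(\R^3)$ to those of some $\gamma^{in}$. By \eqref{DefD} and \eqref{BdQ}, $\gamma^{in}(x)$ commutes with the $\tau_n$. We set
\[
F_j^{in}(x,k)=\la\varphi_j(k)|\gamma^{in}(x,k)|\varphi_j(k)\ra .
\]
We do not assume that $\gamma^{in}$ commutes with $H$, nor that any of these limits is strong.

Given a sheet $(\mathcal O,\eps,\varphi)$, for a.e.\ $k\in\mathcal O$ there is exactly one $j$ such that $\eps(k)=\eps_j(k)$. The \emph{distribution function on the sheet} is $F(t,x,k):=F_j(t,x,k)$ for this $j$, and $F^{in}$ is defined in the same way.

\begin{theorem}\label{T-Limit}
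Let $V\in C(\R^3/\Z^3)$ be nonnegative, and let $\kappa\in[0,1]$ and $\mu\ge0$. Let $(R_\hbar,A_\hbar)$, $\hbar\to0$, be finite energy solutions of \eqref{vN}--\eqref{Wave} satisfying \eqref{Hyp}. Along a subsequence, the conclusions of Theorem \ref{T-Avg} hold, $(E_\hbar,B_\hbar)$ converges to $(E,B)$ weakly-$*$ in $L^\infty(\R;L^2(\R^3))$, and, in the sense of distributions,
\begin{equation}\label{RhoJ}
\rho_\hbar\to\rho:=\sum_j\int_{\T^3}\tr F_j\dd k,\qquad J_\hbar\to J:=\sum_j\int_{\T^3}\nabla\eps_j\,\tr F_j\dd k .
\end{equation}
The limit has the following properties.

(1) The fields have initial data $(E^{in},B^{in})$ and solve
\[
\partial_tE-\nabla\times B=-J,\qquad\partial_tB+\nabla\times E=0,\qquad\nabla\cdot E=\rho,\qquad\nabla\cdot B=0 .
\]

(2) On every sheet, $F$ is a weak solution on $\R\times\R^3\times\mathcal O$, with initial data $F^{in}$, of
\begin{equation}\label{VM}
\partial_tF+v\cdot\nabla_xF+(E+v\times B)\cdot\nabla_kF=i\big[\tfrac\kappa2\sigma\cdot B+\mu\mathcal N,F\big],
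\end{equation}
where $v=\nabla\eps(k)$ and
\[
\mathcal N(t,x,k)=\sum_j\int_{\T^3}\Big(\int_Y|\varphi(k,w)|^2|\varphi_j(k',w)|^2\dd w\Big)F_j(t,x,k')\dd k'.
\]

(3) For a.e.\ $t$, one has $\int\rho(t,x)\dd x=\sum_j\iint\tr F_j^{in}\dd x\dd k$ and
\[
\sum_j\iint\eps_j\tr F_j(t)\dd x\dd k+\tfrac12\int\big(|E(t)|^2+|B(t)|^2\big)\dd x\le\limsup_{\hbar\to0}\,\sup_{t'\in\R}\mathcal E_\hbar(t').
\]
\end{theorem}

\begin{proof}
We may assume that $(A_\hbar,A_{0,\hbar})\to(A,A_0)$ weakly-$*$ in $L^\infty_t\dot H^1$, and that $\partial_tA_\hbar\to\partial_tA$ weakly-$*$ in $L^\infty_tL^2$. This gives the convergence of the fields.

We shall use the following variant of \eqref{Unfold}. If $f_\hbar$ is bounded in $L^1_{loc}(\R^4)$, then for $\eta\in C_c^\infty(\R^4)$ and $\vartheta\in C_c^\infty(\R^3)$,
\begin{equation}\label{Unfold2}
\iiint\eta(t,x)\vartheta(w)f_\hbar(t,z+\hbar w)\dd w\dd x\dd t=\iint\eta(t,x)\Theta(\tfrac x\hbar)f_\hbar(t,x)\dd x\dd t+O(\hbar).
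\end{equation}

\smallskip
\emph{Step 1: charge, current and energy.} Choose a real $\chi\in C_c^\infty(\R^3)$ such that $\sum_n\tau_n(\chi^2)=1$. One has
\begin{align*}
\tr(\chi\gamma_\hbar\chi)&=\int\chi^2\rho_\hbar(t,z+\hbar w)\dd w,\\
\re\tr(p\chi\gamma_\hbar\chi)&=\int\chi^2J_\hbar(t,z+\hbar w)\dd w+\int\chi^2\hbar a\,\rho_\hbar(t,z+\hbar w)\dd w.
\end{align*}
The last integral tends to $0$ in $L^\infty_tL^1_x$ by \eqref{BdKin}. By Theorem \ref{T-Avg} (3) and \eqref{Unfold2} with $\Theta=1$, we get $\rho_\hbar\to\tr(\chi\gamma\chi)$ and $J_\hbar\to\re\tr(p\chi\gamma\chi)$ in $\mathcal D'(\R^4)$.

The map $I_k:f\mapsto\chi e^{ik\cdot w}f$ is an isometry from $L^2(\R^3/\Z^3)$ to $L^2(\R^3)$, and $\re\la I_kf,pI_kf\ra=\la f,(p+k)f\ra$. For each bounded periodic operator,
\begin{equation}\label{Fiber}
\chi\gamma\chi=\int_{\T^3}I_k\gamma(k)I_k^*\dd k .
\end{equation}
With \eqref{LocEq} and \eqref{FH}, this proves \eqref{RhoJ}. The series converge absolutely because $p\chi\gamma^{1/2}\in\mathcal L^2$.

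The estimates in Step 4 of the proof of Theorem \ref{T-Avg} also hold at $t=0$. There the finite rank parts converge weakly-$*$. With \eqref{Fiber}, this shows that $\rho_\hbar(0)\to\tr(\chi\gamma^{in}\chi)=\sum_j\int\tr F_j^{in}\dd k$ in $\mathcal D'(\R^3)$.

By \eqref{Wave} and the continuity equation, $(E_\hbar,B_\hbar)$ solves Maxwell's equations with charge $\rho_\hbar$ and current $J_\hbar+\frac{\kappa\hbar}2\nabla\times S_\hbar$. These equations are linear and $S_\hbar$ is bounded in $L^\infty_tL^1_x$, which proves (1). The continuity equation also passes to the limit, together with its initial condition. Since $\rho,J\in L^\infty_tL^1_x$, the total charge is conserved.

For the energy, observe that
\[
\sum_j\int\eps_j\tr F_j\dd k=\tfrac12\|\chi p\gamma^{1/2}\|_{\mathcal L^2}^2+\|\chi V^{1/2}\gamma^{1/2}\|^2_{\mathcal L^2}.
\]
Computed in an orthonormal basis of smooth functions, the right-hand side is a series of nonnegative matrix elements of $\gamma$. By \eqref{LocKin} and \eqref{BdKin}, the integral in $x$ of the same expression for $\gamma_\hbar$ is $\int(\frac12\mathcal T_\hbar+V(\frac x\hbar)\rho_\hbar)\dd x+o(1)$, uniformly in $t$. Moreover $\hbar\int B_\hbar\cdot S_\hbar\dd x=O(\hbar^{1/4})$ by \eqref{Apriori}. We integrate over an arbitrary time interval, and use Fatou's lemma and the weak lower semicontinuity of the field energy. This proves (3).

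\smallskip
\emph{Step 2: weak limits of the local fields.} Let $f_\hbar$ be a component of $\nabla A_\hbar$ or of $\nabla A_{0,\hbar}$, with weak limit $f$. Let $\mathcal W$ be $\partial_t^2-\Delta$ in the first case and $-\Delta$ in the second. By \eqref{Wave} and \eqref{Apriori}, $\mathcal Wf_\hbar$ is a sum of first derivatives of functions bounded in $L^\infty_tL^{5/4}_x$, and of $\hbar$ times second derivatives of such functions. We test this equation against $\hbar^2\eta e^{2\pi im\cdot x/\hbar}$, with $m\in\Z^3\setminus\{0\}$, and obtain
\[
4\pi^2|m|^2\iint f_\hbar\,\eta\,e^{2\pi im\cdot x/\hbar}\dd x\dd t=O(\hbar).
\]
Expanding $\Theta$ in \eqref{Unfold2} in a Fourier series shows that $f_\hbar(t,z+\hbar w)\rightharpoonup f(t,x)$ weakly in $L^2_{loc}(\R^7)$. In other words,
\[
\nabla_wa\rightharpoonup\nabla A(t,x),\qquad\nabla_wa_0\rightharpoonup\nabla A_0(t,x).
\]
The functions $a$ and $a_0$ are bounded in $L^2_{loc}$ and have mean zero on $Y$. Therefore, weakly in $L^2_{loc}$,
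\begin{equation}\label{WeakFields}
a\rightharpoonup(w\cdot\nabla)A,\qquad a_0\rightharpoonup w\cdot\nabla A_0,\qquad b_n\rightharpoonup(n\cdot\nabla)A .
\end{equation}
The cell means $\partial_t\bar A_\hbar$ converge weakly to $\partial_tA$. Finally, by Theorem \ref{T-Avg} (3), $N_\hbar(t,z+\hbar w)$ converges in $L^1_{loc}(\R^7)$ to the density matrix of $\gamma$, which is
\[
N(t,x,w)=\sum_j\int_{\T^3}F_j(t,x,k)|\varphi_j(k,w)|^2\dd k .
\]

\smallskip
\emph{Step 3: the nonlinear terms.} Let $u,u'\in X$. By \eqref{BdQ}, $Qu$ is bounded in $L^{4/3}_{loc}(\R^4;L^2_w)$. The term $\frac\hbar2|a|^2u$ tends to $0$ in this space, by \eqref{Bda} and \eqref{g1}. Hence, by Step 2, $Qu$ converges weakly to $Q_0u$, where
\[
Q_0=-\Lambda-E\cdot w-\tfrac\kappa2\sigma\cdot B+\mu(\tr N-N),\qquad\Lambda=\sum_{j,l=1}^3\partial_jA_l\,w_jp_l .
\]
Take now a cutoff $0\le\chi\le1$ equal to $1$ on $B(0,L)$. By \eqref{BdQ},
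\[
|\la u|Q(1-\chi)\gamma_\hbar|u'\ra|\le CL^{-1}(g_1+g_2).
\]
By Theorem \ref{T-Avg} (2), $\chi\gamma_\hbar u'$ converges strongly in $L^4_{loc}(\R^4;L^2_w)$. We let $\hbar\to0$ and then $L\to\infty$, and we exchange the roles of $u$ and $u'$. This gives
\begin{equation}\label{LimQ}
\la u|[Q,\gamma_\hbar]|u'\ra\rightharpoonup\la u|[Q_0,\gamma]|u'\ra\qquad\text{weakly in }L^1_{loc}(\R^4).
\end{equation}
Taylor's formula in \eqref{EqS} shows that
\[
\la u|D_n|u'\ra=-ib_n\cdot\la u|[w,\tau_n^*\gamma_\hbar\tau_n]|u'\ra+O(\hbar|b_n|^2).
\]
The remainder tends to $0$ in $L^\infty_tL^1_x$. By \eqref{WeakFields} and Theorem \ref{T-Avg} (1),
\begin{equation}\label{LimD}
\la u|D_n|u'\ra\rightharpoonup-i\sum_{j,l}n_j\partial_jA_l\,\la u|[w_l,\gamma]|u'\ra\qquad\text{weakly in }L^1_{loc}(\R^4).
\end{equation}

\smallskip
\emph{Step 4: the Vlasov equation.} Let $u=u_\Phi$ be a wave packet on the given sheet. Let $\tilde\eps=\sum_mc_me^{-im\cdot k}$ be smooth, real, and equal to $\eps$ near $\supp\Phi$. By \eqref{EqT} and \eqref{Shift},
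\[
i\partial_t\la u|\gamma_\hbar|u\ra=\sum_mc_m\Big\la u\Big|\frac{\gamma_\hbar(t,x-\hbar m)-\gamma_\hbar(t,x)}\hbar-D_{-m}\Big|\tau_mu\Big\ra+\la u|[Q,\gamma_\hbar]|u\ra .
\]
We multiply by $\eta\in C_c^\infty(\R^4)$, integrate over $t>0$ or over $t<0$, and move the difference quotient onto $\eta$. The series converges uniformly in $\hbar$, by \eqref{BdQ} and the rapid decay of $c_m$. Note that $\sum_mc_mm_j\tau_mu=iu_{v_j\Phi}$. With \eqref{LimQ} and \eqref{LimD}, we obtain
\begin{equation}\label{PreVM}
\begin{aligned}
i\partial_t\la u|\gamma|u\ra={}&-i\sum_j\partial_{x_j}\la u|\gamma|u_{v_j\Phi}\ra+\sum_{j,l}\partial_jA_l\,\la u|[w_l,\gamma]|u_{v_j\Phi}\ra\\
&+\la u|[Q_0,\gamma]|u\ra,
\end{aligned}
\end{equation}
with initial value $\la u|\gamma^{in}|u\ra=\int F^{in}\Phi^2\dd k$.

It remains to compute these terms in the Bloch representation. By \eqref{LocEq}, $\gamma(k)\varphi(k)=\varphi(k)F(k)$. Thus $\la u_\Phi|\gamma|u_\Psi\ra=\int F\Phi\Psi\dd k$, and
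\begin{align*}
\la u_\Phi|[w_l,\gamma]|u_\Psi\ra
&=\int F\big(\la i\partial_{k_l}(\Phi\varphi),\Psi\varphi\ra-\la\Phi\varphi,i\partial_{k_l}(\Psi\varphi)\ra\big)\dd k\\
&=-i\int F\,\partial_{k_l}(\Phi\Psi)\dd k .
\end{align*}
Since $\nabla\cdot A=0$, the operator $\Lambda$ is symmetric, and acts as $\sum\partial_jA_l\,(p+k)_l\,i\partial_{k_j}$. By \eqref{FH},
\[
2\re\la(p+k)_l\partial_{k_j}(\Phi\varphi),\Phi\varphi\ra=\partial_{k_j}(v_l\Phi^2)-\delta_{jl}\Phi^2 .
\]
Using $\nabla\cdot A=0$ once more, we find that
\[
\la u|[\Lambda,\gamma]|u\ra=-i\sum_{j,l}\partial_jA_l\int F\,\partial_{k_j}(v_l\Phi^2)\dd k .
\]
The last two terms of $Q_0$ are multiplications by a periodic matrix $G(w)$. For such a matrix,
\[
\la u|[G,\gamma]|u\ra=\int\Big[\int_YG|\varphi|^2\dd w,F\Big]\Phi^2\dd k,
\]
and $\int_YN|\varphi|^2\dd w=\mathcal N$. Finally, since $\partial_{k_j}v_l=\partial_{k_l}v_j$,
\[
\sum_{j,l}\partial_jA_l\big(\partial_{k_j}(v_l\Phi^2)-\partial_{k_l}(v_j\Phi^2)\big)=(v\times B)\cdot\nabla_k\Phi^2 .
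\]
Dividing \eqref{PreVM} by $i$, we arrive at
\begin{multline*}
\partial_t\int F\Phi^2\dd k+\nabla_x\cdot\int vF\Phi^2\dd k\\
=\int F\,(E+v\times B)\cdot\nabla_k\Phi^2\dd k+i\int\big[\tfrac\kappa2\sigma\cdot B+\mu\mathcal N,F\big]\Phi^2\dd k .
\end{multline*}
By polarization, $\Phi^2$ can be replaced with any product $\Phi\Psi$, hence with any function in $C_c^\infty(\mathcal O)$. Since $\nabla_k\cdot(E+v\times B)=0$, this is the weak form of \eqref{VM}.
\end{proof}

\begin{remark}
Equation \eqref{VM} also says what happens where bands cross. By \cite[Theorems 2.5 and 4.2]{PR}, a real analytic family of Hermitian matrices has a local analytic orthonormal eigenbasis wherever its discriminant is, in some real analytic coordinates, a monomial times a nonvanishing function. This applies to the finite dimensional reductions of $H(k)$ in the proof of Proposition \ref{P-Nest}, at each real point where the complex zero set of the discriminant is smooth. So every eigenspace is spanned by sheets, except over a set of quasi-momenta of dimension at most one. When bands cross along a surface, electrons thus follow the analytic continuation of their energy, and not the label $j$. Statement (3) shows that no charge is lost on the exceptional set.
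\end{remark}

\begin{remark}
As in \cite{DL,LP}, convergence holds along subsequences. We obtain no rate, and we do not claim that the limit is unique. The restriction to continuous potentials on the cubic lattice matches the hypotheses of Theorem \ref{T-Liu}.
\end{remark}

\begin{example}[Plasmas]
Let $V=0$. Then $\varphi=1$ and $\eps=\frac12|k|^2$ define a sheet over each unit ball of $\R^3$. The corresponding distribution functions patch into a single $F$ on $\R\times\R^3\times\R^3$. The trace of a commutator vanishes, so that $f=\tr F$ solves \eqref{Vlasov} with $v=k$, $\rho=\int f\dd k$ and $J=\int kf\dd k$. Thus $(f,E,B)$ is a global weak solution of the Vlasov--Maxwell system considered in \cite{DL}, with $0\le f\le2$. The exchange field is $\mathcal N=\int F\dd k$.
\end{example}

\begin{example}[Metals]
Let $P_\hbar$ be the spectral projection of $-\frac{\hbar^2}2\Delta+V(x/\hbar)$ on $[0,\eps_F]$, for any Fermi level $\eps_F$. Let $0\le G(x)\le I$ be a smooth, compactly supported $2\times2$ matrix. Take $R_\hbar(0)=\hbar^3GP_\hbar G$ and $A_\hbar(0)=0$. Let $\partial_tA_\hbar(0)$ be any bounded sequence of divergence-free fields in $L^2$, for instance light pulses with wavelength of order $\hbar$. Mass and energy are bounded, so that the solutions given by Proposition \ref{P-Exist} below satisfy \eqref{Hyp}. Since $\gamma_\hbar(0,z)=G(z+\hbar w)\mathbf 1_{H\le\eps_F}G(z+\hbar w)$, Theorem \ref{T-Limit} applies with
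\[
F_j^{in}(x,k)=G(x)^2\,\mathbf 1_{\eps_j(k)\le\eps_F}.
\]
\end{example}

\section{Existence of finite energy solutions}\label{sec:Exist}

We end by checking that \eqref{Hyp} amounts to a condition on the initial data. For a single wave function, global weak solutions were constructed in \cite{GNS} for the Maxwell--Schr\"odinger system, and in \cite{Kieffer} for the Maxwell--Pauli system. The version needed here follows from a standard Galerkin argument.

\begin{proposition}\label{P-Exist}
Fix $\hbar\in(0,1]$. Let $0\le R^{in}\le\hbar^3$ satisfy $\tr((1-\Delta)R^{in})<\infty$, and let $A^{in}\in\dot H^1$ and $\dot A^{in}\in L^2$ be divergence-free. There is a finite energy solution with $(R,A,\partial_tA)(0)=(R^{in},A^{in},\dot A^{in})$, such that $\tr R(t)=\tr R^{in}$ and $\mathcal E(t)\le\mathcal E(0)$ for all $t\in\R$.
\end{proposition}

\begin{proof}
Write $R^{in}=\sum_l\lambda_l|\psi_l^{in}\ra\la\psi_l^{in}|$, with $\lambda_l>0$ and orthonormal $\psi_l^{in}\in H^1$. Choose increasing finite dimensional spaces $\mathcal X_n\subset H^1(\R^3;\C^2)$ containing $\psi_l^{in}$ for $l\le n$, whose union contains a subset of $C_c^\infty$ that is dense in $H^1$. Choose increasing finite dimensional spaces $\mathcal Z_n$ of divergence-free $C_c^\infty$ fields, whose union is dense among the divergence-free $H^1$ fields. Approximate $(A^{in},\dot A^{in})$ in $\dot H^1\times L^2$ by elements of $\mathcal Z_n\times\mathcal Z_n$.

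With $R=\sum_{l\le n}\lambda_l|\psi_l\ra\la\psi_l|$, we solve for $\psi_l\in\mathcal X_n$ and $A\in\mathcal Z_n$ the equations
\begin{gather*}
i\hbar\la\psi,\partial_t\psi_l\ra=\la\psi,\mathcal H\psi_l\ra\qquad(\psi\in\mathcal X_n),\\
\int(\partial_t^2A\cdot\Xi+\nabla A:\nabla\Xi)\dd x=\int\big(J\cdot\Xi+\tfrac{\kappa\hbar}2S\cdot\nabla\times\Xi\big)\dd x\qquad(\Xi\in\mathcal Z_n).
\end{gather*}
This is a finite dimensional Hamiltonian system with polynomial Hamiltonian $\mathcal E$. The energy is conserved, and its value tends to the energy of the data as $n\to\infty$. All the $\psi_l$ solve the same linear equation with a Hermitian matrix, so that they remain orthonormal and $R\le\hbar^3$. Lemma \ref{L-Apriori} and the inequality $\int|A|^2\rho\dd x\le\|A\|_{L^6}^2\|\rho\|_{L^{3/2}}$ show that
\[
\sum_l\lambda_l\|\psi_l\|_{H^1}^2+\|\nabla A\|_{L^2}+\|\partial_tA\|_{L^2}\le C_\hbar
\]
uniformly in $n$ and $t$. In particular the solutions are global, and $\mathcal H(t):H^1\to H^{-1}$ is uniformly bounded.

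For fixed $\psi$ and $\Xi$, the functions $\la\psi,\psi_l\ra$ and $\int\partial_tA\cdot\Xi\dd x$ are Lipschitz in $t$, uniformly for large $n$. Along a subsequence, $\psi_l(t)$, $A(t)$ and $\partial_tA(t)$ therefore converge weakly in $H^1$, $\dot H^1$ and $L^2$, for all $t$ and $l$. By Rellich's theorem, $\psi_l(t)$ and $A(t)$ converge strongly in $L^r_{loc}$ for $r<6$.

The indices $l>L$ contribute at most $C(\sum_{l>L}\lambda_l)^{1/2}$ to the $L^1$ norms of $N$ and $J$. Hence $N(t)$, which is bounded in $L^1\cap L^3$, converges in $L^2_{loc}$, while $J(t)$ converges weakly in $L^{5/4}$ and $A_0(t)$ weakly in $\dot H^1$. Each term in the equations contains at most one factor that converges only weakly, and we can pass to the limit.

The limit solves \eqref{Wave} and $i\hbar\partial_t\psi_l=\mathcal H\psi_l$, with $\psi_l\in L^\infty_tH^1\cap W_t^{1,\infty}H^{-1}$. At this regularity one may differentiate $\la\psi_l,\psi_{l'}\ra$, as well as $\la\psi_l,\eta\psi_l\ra$ for $\eta\in C_c^\infty(\R^3)$. This shows that the $\psi_l$ remain orthonormal, and gives the continuity equation. Thus $R=\sum_l\lambda_l|\psi_l\ra\la\psi_l|$ has the same nonzero eigenvalues as $R^{in}$, and solves \eqref{vN}. All the terms of $\mathcal E$ are nonnegative, so that the energy inequality follows from weak lower semicontinuity and Fatou's lemma.
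\end{proof}

\end{document}
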